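\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{coro}[defn]{Corollary}
\newtheorem{rk}[defn]{Remark}
\newtheorem{ques}[defn]{Question}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\eps}{\epsilon}

\title{Symmetry breaking for conical Ricci expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conical gradient Ricci expander need not inherit the continuous symmetries of its asymptotic cone, even if its fundamental group comes from infinity. This answers two questions of Deruelle in every dimension $n\geq4$. In dimensions $7$, $8$ and $9$ the cone can be taken Ricci flat, or equal to the cone of a smooth shrinking soliton. In the second case one obtains a Ricci flow which is $SU(2)$-invariant up to its singular time and loses this symmetry afterwards. The examples come from a surgery theorem for expanders with a short Killing circle.
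\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the symmetries of Ricci flows that come out of cones. A \emph{gradient Ricci expander} is a complete connected Riemannian manifold $(M^n,g)$ with a function $f$ such that
$$\Ric(g)+\frac g2=\nabla^2f.$$
We fix the additive constant in $f$ by $|\nabla f|^2+R=f$. An expander generates a self-similar Ricci flow for $t>0$, whose initial condition is a cone when the curvature decays quadratically. This makes expanders the natural way to continue a flow past a conical singularity \cite{FIK,AK,BC}.

\begin{defn}\label{def-ac}
An expander is \emph{asymptotically conical}, with link a closed manifold $(X,g_X)$, if the complement of a compact set is identified with $(r_0,\infty)\times X$ in such a way that $f=r^2/4$, $\nabla f$ is a multiple of $\partial_r$, and
$$|\nabla^j(g-dr^2-r^2g_X)|=O(r^{-2-j}),\qquad j\geq0.$$
A Killing field $U_X$ of $X$ \emph{extends} if $(M,g)$ has a Killing field $U$ with $|U-U_X|=o(r)$.
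\end{defn}

By \cite{Der2}, such coordinates exist as soon as $|\nabla^j\Rm|=O(d^{-2-j})$ for all $j$, where $d$ is the distance to a point. They are obtained by flowing a level set of $f$ along $\nabla f$.

A complete Ricci flow with bounded curvature keeps the isometries of its initial metric \cite{CZ} and acquires no new ones \cite{Kot}. Deruelle \cite[Questions 1.12 and 1.13]{Der1} asked whether the first statement survives when the initial metric is a cone:
\begin{itemize}
\item[(Q1)] Does every Killing field of $X$ extend? Is $\dim\Isom(M,g)\geq\dim\Isom(X,g_X)$?
\item[(Q2)] If $\pi_1(M,X)$ is trivial, does every connected group of isometries of $X$ extend to an isometric action on $M$?
\end{itemize}

Symmetries are known to extend under curvature positivity \cite{Cho,CF,Der3}, and holomorphic symmetries extend in the K\"ahler case by uniqueness \cite{CDS}. Law \cite{Law} proved that the number of lost Killing fields is at most the dimension of the weighted $L^2$ kernel of the stability operator. A cone can have many expanders \cite{AK,BCC}, as well as forward evolutions that are not self-similar \cite{DOS}. However, the expanders of Angenent and Knopf \cite{AK}, which show that Ricci flow through singularities is not unique, keep all the continuous symmetries of the cone. Question (Q2) is modelled on a statement of Anderson and Herzlich \cite[Theorem 1.3]{AH} for conformally compact Einstein metrics. Delay \cite{Del} recently gave a counterexample to that statement by a bifurcation argument.

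We answer (Q1) and (Q2) in the negative. We begin with Ricci flat cones, for which the results of \cite{Der1} are most complete. View $\Sp^3$ as the group $SU(2)$ of unit quaternions, let $\Z_k$ act by right multiplication by $e^{2\pi\mathbf i/k}$, and put
$$X_k(A,B):=\Sp^p(A)\times\Sp^3(B)/\Z_k,$$
where $A$ and $B$ are the radii. For $k\geq3$ the Killing algebra of this homogeneous space is $\mathfrak{so}(p+1)\oplus\mathfrak{su}(2)\oplus\R$. Here $\mathfrak{su}(2)$ acts on the left and $\R$ is the Hopf field. For $p\geq2$, the cone over $X_k(A,B)$ is Ricci flat exactly when $(A,B)=(A_*,B_*)$, where
$$A_*^2=\frac{p-1}{p+2},\qquad B_*^2=\frac2{p+2}.$$

\begin{theo}\label{main-flat}
Let $n\in\{7,8,9\}$ and $p=n-4$. There is a neighbourhood $\mathcal V$ of $(A_*,B_*)$ with the following property. For every $(A,B)\in\mathcal V$ and every sufficiently large $k$, there is a simply connected asymptotically conical gradient expander with link $X_k(A,B)$ whose Killing algebra is $\mathfrak{so}(p+1)\oplus\R$. No nonzero element of $\mathfrak{su}(2)$ extends to it.
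\end{theo}

Angenent and Knopf \cite{AK} constructed a sequence of complete asymptotically conical gradient \emph{shrinking} solitons on $\R^{p+1}\times\Sp^3$, invariant under $SO(p+1)\times SO(4)$, whose cones converge to the Ricci flat one. Combining their theorem with ours gives the second main result.

\begin{theo}\label{main-flow}
Let $n\in\{7,8,9\}$. There is an $n$-dimensional Ricci flow $(g(t))_{t\in\R}$, smooth except at one point at time $0$, such that:
\begin{itemize}
\item for $t<0$ it is a complete gradient shrinker, on which $SU(2)$ acts by isometries;
\item $g(0)$ is a cone, and for $t>0$ the flow is a complete gradient expander;
\item only finitely many elements of $SU(2)$ extend to isometries of the flow for $t>0$.
\end{itemize}
In particular, the shrinker has a three-parameter family of self-similar continuations, no two of which are related by an isometry equal to the identity for $t<0$.
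\end{theo}

In dimension three, by contrast, Ricci flow through singularities is unique \cite{BK}.

To an expander with Ricci flat cone, \cite{Der1} associates the tensor $\mathfrak{Ric}(g)=\lim f^{n/2-1}e^f\Ric(g)$ on the link. It determines the metric near infinity; see also \cite{DS}. The first theorem shows that this tensor can be less symmetric than the link.

\begin{coro}\label{coro-ric}
For the expanders of Theorem \ref{main-flat} with $(A,B)=(A_*,B_*)$, the tensor $\mathfrak{Ric}(g)$ is not invariant under any circle subgroup of $SU(2)$.
\end{coro}

The third main result covers every dimension $n\geq4$.

\begin{theo}\label{main-torus}
Let $p\geq1$, $q\geq2$ and $n=p+q+1$. Let $T$ be a flat torus of dimension $q-1$, and let $N\geq1$. There is a homogeneous product metric on $X=\Sp^p\times T\times\Sp^1$ which is the link of $N$ pairwise non-homeomorphic asymptotically conical gradient expanders. Each of them has trivial $\pi_1(M,X)$ and Killing algebra $\mathfrak{so}(p+1)\oplus\R$, and no nonzero translation field of $T$ extends to it. If $p\geq2$, the cone can be taken to have positive scalar curvature.
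\end{theo}

All these examples come from one construction. Write
$$Lh:=\Delta h+\nabla_{\nabla f}h+2\Rm*h$$
for the stability operator on symmetric $2$-tensors. Our conventions are listed in Appendix \ref{app}.

\begin{theo}\label{main-surgery}
Let $(M^n,g,f)$, $n\geq4$, be an asymptotically conical gradient expander with link $X$. Let $G$ be a compact group of isometries preserving $f$, let $S\subset G$ be a normal circle subgroup acting freely, and let $o$ be an orbit of $S$. Assume that:
\begin{enumerate}
\item[(i)] $\mathcal O:=G\cdot o$ is a finite union of orbits of $S$, and the elements of $G$ that fix $o$ pointwise have no common nonzero fixed normal vector;
\item[(ii)] every $G$-invariant solution of $Lh=0$ with $|h|=O(e^{-f/2})$ vanishes.
\end{enumerate}
Let $M_k$ be obtained from $M/\Z_k$, where $\Z_k\subset S$, by replacing a tubular neighbourhood of each circle of $\mathcal O/\Z_k$ by $D^2\times\Sp^{n-2}$. Then, for all large $k$, $M_k$ carries a $G$-invariant asymptotically conical gradient expander with link $X/\Z_k$.

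Moreover, the surgery regions $D_i\cong D^2\times\Sp^{n-2}$ and a constant $c_k$ can be chosen so that the set $\{|\Rm|\geq c_k\}$ is contained in $\bigcup D_i$ and meets every $D_i$.
\end{theo}

Let us describe the mechanism. The circles of $M/\Z_k$ have length of order $1/k$. Near one of them the metric looks like $\R^{n-1}\times\Sp^1$, which is also the geometry at infinity of the Riemannian Schwarzschild metric. We glue in a small copy of the latter and correct the error by a tensor with Gaussian decay, so the cone does not change. Since the curvature concentrates in the surgery regions, no continuous symmetry can move them. For Theorem \ref{main-flat}, $M=\R^{p+1}\times\Sp^3$ and $\mathcal O$ consists of the twelve Hopf circles over the vertices of an icosahedron. The main work is then condition (ii), because we have no freedom to perturb the cone. The icosahedral group removes all low harmonics except the constant ones, and these are treated by a transversality argument.

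Black holes localized at a minimum of the lapse function are familiar in physics \cite{AMW,FT}. Small Schwarzschild metrics have recently been glued into Einstein metrics with positive cosmological constant; see \cite{LR} and the references there. The weighted blow-up scheme of Section \ref{sec-surgery} is a standard one. The spiralling used in Section \ref{sec-warped} goes back to B\"ohm \cite{Boh}, and was used in \cite{AK} to construct expanders near the Ricci flat cone. We go through that analysis again because we need nondegeneracy and a curvature bound.

\begin{rk}
Gluing only produces a soliton vector field. Proposition \ref{prop-gradient} shows that this field is a gradient. It applies to any expanding soliton with vector field $\frac12r\partial_r$ near infinity whose metric approaches a cone at the rate of Definition \ref{def-ac}. It therefore also answers the question of Bamler and Chen \cite[Section 1.3]{BC} whether such a soliton must be gradient. This was known under positive curvature \cite{Der3}, and along deformations of gradient solitons \cite{BC}.
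\end{rk}

Our four-dimensional cones have negative scalar curvature, and all our examples keep a circle action. We leave the following open.

\begin{ques}
Can symmetry break for a four-dimensional cone of nonnegative scalar curvature? Can an expander with homogeneous link have a finite isometry group?
\end{ques}

Section \ref{sec-schw} studies the linearized equation on the Schwarzschild manifold, and Section \ref{sec-surgery} proves Theorem \ref{main-surgery}. Section \ref{sec-warped} constructs the expanders to which it is applied. The remaining statements are proved in Section \ref{sec-proofs}. Throughout, $m:=n-1\geq3$.

\section{Decaying deformations of the Schwarzschild metric}\label{sec-schw}

Let $\gamma$ be the unit round metric on $\Sp^{m-1}$. The Schwarzschild manifold is $\mathcal S=\R^2\times\Sp^{m-1}$ with the Ricci flat metric
$$g_{\mathcal S}=N^2d\theta^2+dt^2+\varrho^2\gamma,\qquad N^2=1-\varrho^{2-m},\qquad dt=\frac{d\varrho}N.$$
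Here $\varrho\geq1$, $t=0$ where $\varrho=1$, and $\theta$ has period $l_0:=4\pi/(m-2)$. One has $N_t=\frac{m-2}2\varrho^{1-m}$. With $x=\varrho\,\omega\in\R^m$, $\omega\in\Sp^{m-1}$, the metric is $|dx|^2+d\theta^2+O(\varrho^{2-m})$ and the curvature is $O(\varrho^{-m})$. We denote by $Y$ the slice $\{\theta=0\}$, and by $A,B$ indices on the sphere.

If $h$ is a smooth $\theta$-invariant symmetric $2$-tensor, then $h_{tt}$, $h_{AB}$, $N^{-2}h_{\theta\theta}$ and $N^{-2}h_{\theta A}$ are smooth even functions of $t$, while $h_{tA}$ and $N^{-2}h_{t\theta}$ are smooth and odd. Moreover
\begin{equation}\label{bolt}
h_{tt}=N^{-2}h_{\theta\theta}\quad\text{at }t=0.
\end{equation}

The next statement is known in the physics literature through mode analysis \cite{KI}. We give a direct proof, using the lapse as a coordinate as in \cite{Isr}.

\begin{theo}\label{theo-schw}
Let $\Gamma\subset O(m)$ be a closed subgroup fixing no nonzero vector. Let $h$ be a symmetric $2$-tensor on $\mathcal S$, invariant under $\Gamma$ and under translations in $\theta$, such that
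$$\Delta h+2\Rm*h=0,\qquad|h|=O(\varrho^{-1/2}).$$
Then $h\equiv0$.
\end{theo}

\begin{proof}
We have $\Delta|h|\geq-C\varrho^{-m}|h|$. For $0<\nu<m-2$, the function $\varrho^{-\nu}$ is a supersolution of $\Delta+C\varrho^{-m}$ near infinity. Compare $|h|$ with $C'\varrho^{-\nu}+\eta\varrho^{-1/4}$, let $\eta\to0$, and use interior estimates. This gives
\begin{equation}\label{schw-decay}
|\nabla^jh|=O(\varrho^{-\nu-j})\qquad\text{for all }\nu<m-2,\ j\geq0.
\end{equation}
The trace and the divergence of $h$ are harmonic and tend to zero, so they vanish. Hence $h$ solves the linearized Einstein equation.

\begin{claim}\label{claim-gauge}
$h=\Li_Zg_{\mathcal S}$ for a smooth $\theta$-invariant vector field $Z$.
\end{claim}

\begin{proof}[Proof of claim \ref{claim-gauge}]
We treat separately the odd and even parts of $h$ under $\theta\mapsto-\theta$.

The odd part is the first variation of $N^2(d\theta+\mathcal A)^2$, where $\mathcal A$ is a $1$-form on $Y$. The linearized Einstein equation reads $\Div_Y(N^3d\mathcal A)=0$. Pair it with $\mathcal A$ and integrate. There is no boundary term at $t=0$. The boundary term at infinity is $O(\varrho^{m-2-2\nu})$, which tends to zero if $\nu>(m-2)/2$. Thus $d\mathcal A=0$. Since $Y$ is simply connected, $\mathcal A=d\psi$ with $\psi$ even in $t$, and we take $Z=\psi\,\partial_\theta$.

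Now let $h$ be even. Define a smooth vector field $Z$ by
$$Z^t=\frac{h_{\theta\theta}}{2NN_t},\qquad\varrho^2\gamma_{AB}\,\partial_tZ^B=h_{tA}-\partial_AZ^t,\qquad Z^B|_{t=0}=0.$$
Then
$$h-\Li_Zg_{\mathcal S}=2\phi\,dt^2+\varrho^2\mathsf k_t,\qquad\phi=\tfrac12h_{tt}-\partial_tZ^t,$$
where $\mathsf k_t$ is a family of symmetric $2$-tensors on the sphere. By (\ref{bolt}) and (\ref{schw-decay}),
\begin{equation}\label{phi-bc}
\phi|_{t=0}=0,\qquad\phi=o(\varrho^{m-2}).
\end{equation}

We linearize the static equations $N\Ric_Y=\nabla^2N$ and $\Delta_YN=0$ among metrics $e^{2\phi}dt^2+\gamma_t$ on $Y$, with $N(t)$ unchanged. Let $\mathbf n$, $\mathrm{II}$ and $\mathsf H$ be the unit normal, second fundamental form and mean curvature of the level sets of $t$. The equation $\Delta_YN=0$ gives
$$\mathsf H=e^{-\phi}(\mathsf H_0+\phi_t),\qquad\mathsf H_0:=(m-1)N/\varrho.$$
The first static equation gives $\Ric_Y(\mathbf n,\mathbf n)=-\mathsf H\,\mathbf n(N)/N$. The Riccati equation thus becomes
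$$\mathbf n(\mathsf H)+e^{-\phi}\Delta_{\gamma_t}e^\phi+|\mathrm{II}|^2=\mathsf H\,\mathbf n(N)/N.$$
The background level sets are umbilic, so $|\mathrm{II}|^2=\mathsf H^2/(m-1)$ to first order. We obtain
$$\phi_{tt}-\Big(\frac{(m-3)N}\varrho+\frac{N_t}N\Big)\phi_t+\varrho^{-2}\Delta_\gamma\phi=0.$$
This equation has no zeroth order term, and $\varrho^{m-2}$ solves it. By (\ref{phi-bc}) and the maximum principle, $|\phi|\leq\eta\varrho^{m-2}$ for every $\eta>0$. Hence $\phi=0$.

It follows that $\mathsf H$ and $\Ric_Y(\mathbf n,\cdot)$ are unchanged to first order. So $\partial_t\mathsf k_t$ is trace free, and it is divergence free by the Codazzi equation. Since $R_Y=0$, the Gauss equation shows that $\mathsf k_t$ does not change the scalar curvature of $\gamma$ to first order. Decompose
$$\mathsf k_t=\Li_\xi\gamma+u\gamma+\mathsf k_t^{TT},$$
with $\mathsf k_t^{TT}$ trace free and divergence free. The field $\xi$ and the function $u$ can be taken independent of $t$. The scalar curvature condition is $\Delta_\gamma u+(m-1)u=0$, so $u\gamma=-\frac12\Li_{\nabla u}\gamma$. After adding $\xi-\frac12\nabla u$ to $Z$, we may assume that $\mathsf k_t=\mathsf k^{TT}_t$.

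Lie derivatives do not contribute to the $TT$ part of $\varrho^{-2}h_{AB}$. Hence $\mathsf k_t$ is that $TT$ part, and it tends to zero. The tensor $\varrho^2\mathsf k_t$ is trace free and divergence free on $\mathcal S$, and solves the linearized Einstein equation. By (\ref{app-tt}),
$$\partial_t^2\mathsf k+(\mathsf H_0+N_t/N)\,\partial_t\mathsf k+\varrho^{-2}(\Delta_\gamma-2)\mathsf k=0.$$
So $|\mathsf k|_\gamma^2$ is subharmonic on $\mathcal S$, and $\mathsf k=0$.
\end{proof}

It remains to control $Z$. We have
$$h_{tt}=2\partial_tZ^t,\qquad h_{t\theta}=N^2\partial_tZ^\theta,\qquad h_{tA}=\partial_AZ^t+\varrho^2\gamma_{AB}\partial_tZ^B.$$
Integrating, $Z^t$ and $Z^\theta$ are $O(\varrho^{1/2})$ together with their angular derivatives, and $(Z^B)$ converges in $C^1(\Sp^{m-1})$ at rate $\varrho^{-1/2}$. The limit is a Killing field of the sphere, because $\varrho^{-2}h_{AB}\to0$. Subtract it from $Z$ and average over $\Gamma$. Then $Z$ is $\Gamma$-invariant and $|Z|=O(\varrho^{1/2})$.

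Moreover $\Delta Z=\Div h-\frac12\nabla\tr h=0$. By interior estimates, the components of $Z$ in the coordinates $(x,\theta)$ have Euclidean Laplacian $O(\varrho^{-5/2})$. Each is therefore the sum of an $O(\varrho^{-1/2})$ term and of a harmonic function of sublinear growth on an exterior domain of $\R^m$. So $Z$ converges to a constant vector. By $\Gamma$-invariance this vector is $c\,\partial_\theta$. The field $Z-c\,\partial_\theta$ is harmonic and tends to zero, so it vanishes. Hence $h=0$.
\end{proof}

\section{Proof of theorem \ref{main-surgery}}\label{sec-surgery}

\subsection{The approximate soliton}

The normal exponential map of $o$ and the action of $S$ give coordinates $(x,\theta)\in B^m\times\R/l\Z$ near $o$, where $l$ is the length of $o$ and $S$ translates $\theta$. Put $\rho=|x|$. The coefficients of $g$ do not depend on $\theta$, and $g=|dx|^2+d\theta^2+O(\rho)$. As $S$ is normal, the stabilizer of $o$ acts by maps $(x,\theta)\mapsto(\mathsf Ax,\pm\theta+c)$ with $\mathsf A\in O(m)$. We transport these coordinates by $G$ to the other circles of $\mathcal O$.

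On $M/\Z_k$ the period of $\theta$ is $l/k=:\eps l_0$. Identify $(\mathcal S,\eps^2g_{\mathcal S})$ with these coordinates by $x=\eps\varrho\,\omega$ and by rescaling $\theta$ by $\eps$. Replacing each set $\{\rho\leq2\eps\}$ by $\{\varrho\leq2\}$ gives $M_k$. We extend $\rho$ to the inserted pieces by $\rho=\eps\varrho$.

Let $\chi$ be a fixed cutoff function of $\rho/\sqrt\eps$, equal to $1$ for $\rho\leq\sqrt\eps$ and to $0$ for $\rho\geq2\sqrt\eps$. Define
$$\hat g:=\chi\,\eps^2g_{\mathcal S}+(1-\chi)g,\qquad\hat V:=(1-\chi)\nabla f,\qquad\mathcal R:=\hat\nabla\hat V-\Ric(\hat g)-\tfrac12\hat g.$$
These are $G$-invariant. For $2\eps\leq\rho\ll1$, the metric $\hat g$ differs from the flat one by $O(\eps/\rho+\rho)$, and each derivative costs a factor $\rho^{-1}$. Consequently $\mathcal R$ is supported in $\{\rho\leq2\sqrt\eps\}$, and
\begin{equation}\label{err}
|\hat\nabla^j\mathcal R|\leq C_j\,\eps^{1/2}\rho^{-2-j}.
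\end{equation}

Fix positive $G$-invariant functions $\ell$ (a scale) and $w$ (a weight) such that
$$(\ell,w)=(\rho,\rho^{-1/2})\ \text{ near }\mathcal O,\qquad(\ell,w)=(f^{-1/2},e^{-f/2})\ \text{ near infinity},$$
and independent of $k$ in between. At a point $y$, pull tensors back by the exponential map to a ball of small fixed radius for the metric $\ell(y)^{-2}\hat g$. On this ball the rescaled metric and the vector field $\ell(y)^2\hat V$ are bounded with all their derivatives, uniformly in $y$ and $k$. The functions $w/w(y)$ and $\ell/\ell(y)$ are bounded above and below there. Let $\|h\|_j$ be the supremum over $y$ of $w(y)^{-1}$ times the $C^{j,1/2}$ norm of $\ell(y)^{-2}h$ on this ball. We work with $G$-invariant tensors and with the operator
$$\hat Lh:=\hat\Delta h+\hat\nabla_{\hat V}h+2\Rm(\hat g)*h.$$

\subsection{A priori bounds for the linearized operator}

\begin{prop}\label{prop-linear}
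For large $k$, $\hat L$ is an isomorphism from $\{\|h\|_2<\infty\}$ onto $\{\|\ell^2h\|_0<\infty\}$, and $\|h\|_2\leq C\|\ell^2\hat Lh\|_0$ with $C$ independent of $k$.
\end{prop}

\begin{proof}
We first prove that
\begin{equation}\label{c0}
\sup\frac{|h|}w\leq C\sup\frac{\ell^2|\hat Lh|}w.
\end{equation}
Here $h$ is defined either on $M_k$, with $|h|/w$ bounded, or on $M_k\cap\{f\leq f_1\}$, with $f_1\geq k$ and zero boundary values.

There are constants $K,\rho_0,f_0$, independent of $k$, such that
$$\big(\hat\Delta+\hat\nabla_{\hat V}+2|\Rm(\hat g)|\big)w\leq-\tfrac18\ell^{-2}w\quad\text{on }\{K\eps\leq\rho\leq\rho_0\}\cup\{f\geq f_0\}.$$
On the first set this follows from $\Delta_{\R^m}\rho^{-1/2}\leq-\frac14\rho^{-5/2}$. On the second it follows from
$$\Delta_fe^{-cf}=-\big(c\Delta f+c(1-c)|\nabla f|^2\big)e^{-cf}.$$
This identity also shows that $e^{-f/4}$ is a supersolution on the second set. We add a small multiple of it to $w$ when the domain is noncompact. The maximum principle then gives
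\begin{equation}\label{reduce}
\sup\frac{|h|}w\leq\sup_{\{\rho\leq K\eps\}}\frac{|h|}w+\sup_{\{\rho\geq\rho_0,\ f\leq f_0\}}\frac{|h|}w+8\sup\frac{\ell^2|\hat Lh|}w.
\end{equation}

Suppose that (\ref{c0}) fails. Then there are tensors $h_i$, with $k_i\to\infty$, such that $\sup|h_i|/w=1$ and $\sup\ell^2|\hat Lh_i|/w\to0$. By interior $W^{2,s}$ estimates we may take two limits along a subsequence.

First lift $h_i$ to $M$. It converges in $C^1_{loc}(M\setminus\mathcal O)$ to a $G$-invariant solution of $Lh=0$ with $|h|\leq w$. The circles have codimension $m\geq3$ and $h=O(\rho^{-1/2})$, so $h$ is a distributional solution across $\mathcal O$, hence smooth. By (ii) it vanishes.

Next, near $o$, the tensors $\eps^{1/2}\eps^{-2}h_i$ converge in $C^1_{loc}(\mathcal S)$ to a solution of $\Delta h+2\Rm*h=0$ with $|h|\leq\varrho^{-1/2}$. It is invariant under translations in $\theta$ and under the group in (i). By Theorem \ref{theo-schw} it vanishes.

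So the right-hand side of (\ref{reduce}) tends to zero, a contradiction. This proves (\ref{c0}).

On $G$-invariant tensors, the Dirichlet problem for $\hat L$ on $M_k\cap\{f\leq f_1\}$ has index zero. By (\ref{c0}) it is solvable with a uniform bound. Letting $f_1\to\infty$ gives surjectivity. Injectivity follows from (\ref{c0}), and the bound on $\|h\|_2$ from the interior Schauder estimates at scale $\ell$.
\end{proof}

\subsection{The gradient property}

For a vector field $V$, write $\Delta_V=\Delta+\nabla_V$. The Bochner identity below is the static form of one used by Brendle \cite{Bre}.

\begin{prop}\label{prop-gradient}
Let $(M,g)$ be complete with bounded curvature, and let $2\Ric+g=\Li_Vg$. Assume that there is a smooth proper function $u\geq1$ such that, at infinity,
$$|\nabla u|^2=O(u),\qquad|V-\nabla u|\to0,\qquad\Delta_Vu-u=O(u^{-j})$$
for some $j\geq1$. Then $V=\nabla\Phi$, where $\Delta_V\Phi=\Phi$ and $\Phi-u=O(u^{-j})$.
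\end{prop}

\begin{proof}
Solve $(\Delta_V-1)\psi=u-\Delta_Vu$ on an exhaustion, with zero boundary values. The solutions are uniformly bounded by the maximum principle. Since $(\Delta_V-1)u^{-j}\leq-u^{-j}$ for large $u$, they are uniformly $O(u^{-j})$. Let $\psi$ be a limit. Interior estimates at scale $u^{-1/2}$ give $|\nabla\psi|=O(u^{1/2-j})$. Thus $\Phi:=u+\psi$ satisfies $\Delta_V\Phi=\Phi$, and $Z:=V-\nabla\Phi$ tends to zero.

Consider the operator on vector fields
$$\mathcal DZ:=\Delta_VZ-\Ric(Z)+(\nabla V)^*Z-Z,\qquad\langle(\nabla V)^*Z,Z'\rangle:=\langle Z,\nabla_{Z'}V\rangle.$$
Differentiating $\Delta_V\Phi=\Phi$ gives $\mathcal D\nabla\Phi=0$. The soliton equation and the Bianchi identity give $\Delta V=-\Ric(V)$ and $\nabla_VV+(\nabla V)^*V=2\Ric(V)+V$. So $\mathcal DV=0$ as well, and hence $\mathcal DZ=0$. As $\langle(\nabla V)^*Z,Z\rangle=\Ric(Z,Z)+\frac12|Z|^2$, we obtain
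$$\Delta_V|Z|^2=2|\nabla Z|^2+|Z|^2.$$
The maximum principle gives $Z=0$.
\end{proof}

\subsection{Final step in the proof of theorem \ref{main-surgery}}

By (\ref{app-deturck}), the metric $g_k=\hat g+h$ is an expanding soliton, with vector field $\hat V+W(g_k)$, provided that
$$\hat Lh=-(\mathcal R+\mathcal R^{T})-\mathcal R*h-\mathcal Q(h).$$
We use (\ref{err}) and $\sup w\leq C\eps^{-1/2}$. For $\|h\|_2,\|h'\|_2\ll\eps^{1/2}$ they give
\begin{gather*}
\|\ell^2\mathcal R\|_0\leq C\eps^{3/4},\qquad\|\ell^2\mathcal R*h\|_0\leq C\eps^{1/2}\|h\|_2,\\
\|\ell^2(\mathcal Q(h)-\mathcal Q(h'))\|_0\leq C\eps^{-1/2}(\|h\|_2+\|h'\|_2)\|h-h'\|_2.
\end{gather*}
By Proposition \ref{prop-linear} and the contraction principle, for large $k$ there is a $G$-invariant solution with $\|h\|_2\leq C\eps^{3/4}$. In particular $|h|\leq C\eps^{1/4}$, so $g_k$ is a complete metric. By elliptic regularity at scale $\ell$, $h$ is smooth and all its derivatives are $O(e^{-f/3})$.

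Apply Proposition \ref{prop-gradient} with $u=f+n/2$ near infinity, using (\ref{app-id}). The soliton is gradient, with normalized potential $f_k=\Phi-n/2$. The hypothesis holds for every $j$, also after differentiation. So $f_k-f$ decays faster than any power, and by interior estimates so do its derivatives. The flow lines of $\nabla^{g_k}f_k$ therefore have limiting directions in $X/\Z_k$. They define $G$-equivariant coordinates as in Definition \ref{def-ac}, with link $X/\Z_k$.

Finally, $\eps^2|\Rm(g_k)-\Rm(\hat g)|\leq C\eps^{1/4}$ everywhere. On $\{\rho\leq\sqrt\eps\}$ the function $\eps^2|\Rm(\hat g)|$ equals $c\varrho^{-m}$ for a constant $c>0$, and elsewhere it tends to zero uniformly. So we may take $c_k=c\eps^{-2}/2$, and for $D_i$ the components of $\{\rho\leq2\eps\}$. \qed

\section{Nondegenerate doubly warped expanders}\label{sec-warped}

Let $(F^q,g_F)$ be a flat torus or the unit sphere $\Sp^3$, and write $\Ric(g_F)=\kappa g_F$. Let $p\geq1$ and $m=p+q$. On $\R^{p+1}\times F$ consider
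$$g=dr^2+a(r)^2g_{\Sp^p}+b(r)^2g_F,\qquad f=f(r),$$
and put $\alpha=a'/a$, $\beta=b'/b$ and $H=f'+p\alpha+q\beta$. The equation $\Ric+\frac\lambda2g=\nabla^2f$ becomes
\begin{equation}\label{ode}
\alpha'=-H\alpha+\frac\lambda2+\frac{p-1}{a^2},\qquad\beta'=-H\beta+\frac\lambda2+\frac\kappa{b^2},\qquad H'=\frac\lambda2-p\alpha^2-q\beta^2.
\end{equation}
For each $\lambda,s\in\R$ and $b_0>0$ there is a unique solution that closes up smoothly at $r=0$ with $b(0)=b_0$ and $\Delta f(0)=s$. It depends smoothly on these parameters \cite{Buz,AK,NW}. We call it the \emph{regular solution} $(\lambda,b_0,s)$. For $\lambda>0$ it is a rescaling of the regular solution $(1,\sqrt\lambda\,b_0,s/\lambda)$. Until Section \ref{sub-flat} we take $\lambda=1$.

\subsection{The asymptotic cone}

The function
$$v:=H^2-p\alpha^2-q\beta^2-\frac{p(p-1)}{a^2}-\frac{q\kappa}{b^2}-\frac{m-1}2$$
satisfies $v'=f'$ and $v''+Hv'=v$. For a regular solution, $v(0)=s$. Let $\mathcal U$ be the open set of Cauchy data $(a,b,\alpha,\beta,H)$ for which $a,b,\alpha,\beta,v,f'$ are positive. A regular solution enters $\mathcal U$ exactly when $s>0$.

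The linearization of (\ref{ode}), in the unknowns $\mathsf a=\delta a/a$, $\mathsf b=\delta b/b$ and $\delta H$, is
\begin{equation}\label{lin-ode}
\begin{gathered}
\mathsf a''+H\mathsf a'=-\alpha\,\delta H-\frac{2(p-1)}{a^2}\mathsf a,\qquad\mathsf b''+H\mathsf b'=-\beta\,\delta H-\frac{2\kappa}{b^2}\mathsf b,\\
\delta H'=-2p\alpha\,\mathsf a'-2q\beta\,\mathsf b'.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem-cone}
A solution with data in $\mathcal U$ exists for all larger $r$. The limits $A=\lim a/r$ and $B=\lim b/r$ exist and are positive, and $|\nabla^j\Rm|=O(r^{-2-j})$. The functions $b'$ and $b^2|\Rm|$ converge as $r\to\infty$, locally uniformly in the data. The map $(A,B)$ is $C^1$ on $\mathcal U$, and its differential is given by
$$\delta A/A=\lim\mathsf a,\qquad\delta B/B=\lim\mathsf b.$$
\end{lemma}

\begin{proof}
The equations for $\alpha$, $\beta$ and $v'$ show that $\mathcal U$ is forward invariant. On it, $a$ and $b$ increase and $H\geq p\alpha+q\beta$. So $\alpha$, $\beta$ and $H'$ stay bounded, and the solution is global.

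If $v$ were bounded, $H$ would be bounded, and $v''+Hv'=v$ would bound $v'$ from below by a positive constant. Hence $v\to\infty$. The convergence is monotone, so it is locally uniform in the data, as are all the estimates below. Now $H\geq\sqrt v\to\infty$, so $\alpha,\beta\to0$ and $H'\to\frac12$.

We use repeatedly that $u'+Hu=O(r^{-j})$ implies $u=O(r^{-j-1})$. First $\alpha,\beta=O(r^{-1})$, so $H'=\frac12+O(r^{-2})$. The function $u=\alpha-\frac1{2H}$ satisfies
$$u'+Hu=\frac{p-1}{a^2}+\frac{H'}{2H^2}.$$
The right-hand side is positive for large $r$, which gives $a\geq cr$. It is therefore $O(r^{-2})$, and $u=O(r^{-3})$. So $\alpha=H'/H+O(r^{-3})$ and $a=2AH(1+O(r^{-2}))$. The same holds for $b$. Differentiating the equations shows that each derivative of these expansions gains a factor $r^{-1}$. This proves the assertions about the metric.

Take a solution of (\ref{lin-ode}) with bounded Cauchy data, and let $\mu(r)$ be $1$ plus the supremum of $|\mathsf a|+|\mathsf b|+|\delta H|$ up to $r$. The first two equations give $|\mathsf a'|+|\mathsf b'|\leq C\mu r^{-2}$, and then $\mu'\leq C\mu r^{-2}$. So $\mathsf a$, $\mathsf b$ and $\delta H$ converge, locally uniformly in the data. Thus $\log(a/2H)$ and $\log(b/2H)$ converge in $C^1_{loc}(\mathcal U)$, with the stated differentials.
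\end{proof}

In particular, each regular solution with $s>0$ is an asymptotically conical expander with link $A^2g_{\Sp^p}+B^2g_F$. We write $(A,B)=\Pi(b_0,s)$.

\begin{lemma}\label{lem-radial}
Assume that $d\Pi$ is invertible at $(b_0,s)$. Let
$$h=h_0\,dr^2+h_1a^2g_{\Sp^p}+h_2b^2g_F+\sum_iu_i\,b^2\mathsf k_i,$$
where the coefficients depend only on $r$. Assume that the $\mathsf k_i$ are linearly independent, trace free and divergence free eigentensors of $-(\Delta_F+2\Rm_F*)$ with nonnegative eigenvalues. If $h$ is smooth, $Lh=0$ and $|h|=O(e^{-f/2})$, then $h\equiv0$.
\end{lemma}

\begin{proof}
By (\ref{app-tt}), the $u_i$ decouple and satisfy $u_i\Delta_fu_i\geq0$. So they vanish.

By Appendix \ref{app}, $h$ and the radial field $W'(h)=\Div h-\frac12\nabla\tr h$ solve the linearized soliton equation. Let $Z=z\,\partial_r$, where $z=\frac12\int_0^rh_0$ is bounded. The pair $(h-\Li_Zg,\ W'(h)-[Z,\nabla f])$ has no $dr^2$ component. It therefore gives a solution of (\ref{lin-ode}), with
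$$\mathsf a=\tfrac12h_1-\alpha z\to0,\qquad\mathsf b=\tfrac12h_2-\beta z\to0.$$

The vector $\mathsf U=(\mathsf a/r^2,\mathsf a'/r,\delta H/r,\mathsf b,\mathsf b'/r)$ is smooth at $r=0$. It satisfies $r\mathsf U'=(\mathsf M+O(r))\mathsf U$, for a constant matrix $\mathsf M$ with eigenvalues $0,0,-3,-(p+1),-(p+1)$. No eigenvalue is positive, so a smooth solution is determined by $\mathsf U(0)\in\ker\mathsf M$. The smooth solutions are thus spanned by the variations of $b_0$ and $s$. By Lemma \ref{lem-cone} and the invertibility of $d\Pi$, our solution vanishes.

Hence $h=\Li_Zg$ and $W'(h)=[Z,\nabla f]$. As $W'(\Li_Zg)=\Delta Z+\Ric(Z)$, this means $\Delta_fZ=\frac12Z$. Since $z=h_1/2\alpha\to0$, the maximum principle gives $Z=0$.
\end{proof}

\subsection{The Ricci flat cone}\label{sub-flat}

\begin{prop}\label{prop-flat}
Let $F=\Sp^3$ and $p\in\{3,4,5\}$. Every $(A,B)$ close to $(A_*,B_*)$ equals $\Pi(b_0,s)$ for a regular solution with $s>0$ at which $d\Pi$ is invertible and
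\begin{equation}\label{bounds}
\sup b'<\tfrac{11}{10},\qquad\sup b^2|\Rm|<25.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem-cone} the two suprema are continuous in $(b_0,s)$. By the inverse function theorem it is enough to treat $(A,B)=(A_*,B_*)$.

We now let $\lambda$ vary. Write $a=A_*\sigma e^{3\zeta/m}$ and $b=B_*\sigma e^{-p\zeta/m}$, and introduce the scale invariant variables
$$P=\sigma',\qquad Q=\sigma H,\qquad\Lambda=\lambda\sigma^2,\qquad\eta=\sigma\zeta'.$$
With a dot denoting $\sigma\,d/dr$, the system (\ref{ode}) becomes
\begin{equation}\label{auto}
\begin{gathered}
\dot P=P^2-PQ+\tfrac12\Lambda+(m-1)E(\zeta),\qquad\dot Q=PQ+\tfrac12\Lambda-mP^2-\tfrac{3p}m\eta^2,\qquad\dot\Lambda=2P\Lambda,\\
\dot\zeta=\eta,\qquad\dot\eta=(P-Q)\eta+(m-1)\big(e^{-6\zeta/m}-e^{2p\zeta/m}\big).
\end{gathered}
\end{equation}
Here $E(\zeta)=(pe^{-6\zeta/m}+3e^{2p\zeta/m})/m$ is proper and convex, with minimum $E(0)=1$. The functions $b'$ and $b^2|\Rm|$ are continuous functions of $(P,Q,\Lambda,\zeta,\eta)$.

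The set $I=\{\zeta=\eta=0\}$ is invariant. It contains the fixed point $z_0=(1,m,0,0,0)$. It also contains the \emph{cone orbit} $P=1$, $Q=m+\Lambda/2$, $\Lambda>0$, which is the Ricci flat cone with $f=\lambda r^2/4$.

At $z_0$, the linearization on $I$ has eigenvalues $2,2,1-m$ and is diagonalizable. On the $(\zeta,\eta)$-plane it is $\ddot\zeta+(m-1)\dot\zeta+2(m-1)\zeta=0$. Since $m\leq8$, the corresponding eigenvalues are $-\nu\pm i\omega$, with $\nu=(m-1)/2$ and $\omega>0$.

\begin{claim}\label{claim-bohm}
The regular solution $(0,1,0)$, which is B\"ohm's Ricci flat metric, converges to $z_0$. Along it, $b'<1$ and $b^2|\Rm|\leq24$.
\end{claim}

\begin{proof}[Proof of claim \ref{claim-bohm}]
The potential is constant, so $Q=mP$. Then (\ref{auto}) gives
$$P^2=E(\zeta)+\frac{3p}{m^2(m-1)}\eta^2,\qquad\dot P=-\frac{3p}{m^2}\eta^2.$$
So $P\geq1$ decreases and the forward orbit is bounded. Its limit set is invariant and lies in $\{\eta=0\}$, so it is $\{z_0\}$.

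By (\ref{ode}), $\alpha$ and $\beta$ are positive. From $b''=2(1-b'^2)/b-p\alpha b'$ we get $b'<1$. Let $\Theta=b^2\alpha\beta$, so that $\Theta(0)=2/(p+1)$. Differentiating $H=p\alpha+3\beta$ gives
$$p(p-1)\alpha^2+6p\alpha\beta+6\beta^2=\frac{p(p-1)}{a^2}+\frac6{b^2}.$$
Since $b'<1$, this implies $(p-1)a^{-2}\leq(p-1)\alpha^2+6\alpha\beta$. Hence
$$\frac{\Theta'}\Theta=2\beta-2H+\frac{p-1}{a^2\alpha}+\frac2{b^2\beta}\leq2\beta-(p+1)\alpha+\frac{2\alpha}\Theta\leq\alpha\Big(\frac4\Theta-(p+1)\Big),$$
where we used $\beta=\alpha b'^2/\Theta$. So $\Theta\leq4/(p+1)\leq1$.

Let $K_{ra}$, $K_{rb}$, $K_{aa}$, $K_{ab}$, $K_{bb}$ be $b^2$ times the sectional curvatures of the coordinate planes. Then $K_{ab}=-\Theta\in[-1,0]$ and $K_{bb}=1-b'^2\in[0,1]$. Ricci flatness gives
\begin{gather*}
K_{rb}=p\Theta-2K_{bb}\in[-2,4],\qquad K_{ra}=-\tfrac3pK_{rb}\in[-4,2],\\
(p-1)K_{aa}=3\Theta-K_{ra}\in[-2,7].
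\end{gather*}
The curvature operator is diagonal, so $b^2|\Rm|\leq\max_i\sum_{j\neq i}|K_{ij}|$. The three types of row give at most $24$, $14$ and $10$.
\end{proof}

We use Belitskii's linearization theorem \cite{Bel}: a smooth vector field is $C^1$-conjugate to its linear part near a hyperbolic zero, provided that its eigenvalues satisfy $\operatorname{Re}\lambda_i\neq\operatorname{Re}\lambda_j+\operatorname{Re}\lambda_l$ whenever $\operatorname{Re}\lambda_j<0<\operatorname{Re}\lambda_l$. Here the real parts are $2,-\nu,-2\nu$, with $\nu\in\{\frac52,3,\frac72\}$, so the condition holds.

We obtain $C^1$ coordinates $(u,w)=(u,w_1,w_2)\in\R^2\times\mathbb C\times\R$ on a product of balls $\mathcal B$ around $z_0$. In these coordinates the flow is
$$(u,w)\mapsto(e^{2\tau}u,e^{\tau\mathsf D}w),\qquad e^{\tau\mathsf D}w=(e^{(-\nu+i\omega)\tau}w_1,e^{-2\nu\tau}w_2).$$
The unstable manifold $\{w=0\}$ lies in $I$. At $z_0$ the $w_1$-plane is the $(\zeta,\eta)$-plane. Shrinking $\mathcal B$, we may therefore assume that the $w_1$-planes are transverse to $I$. We may also assume that $b'<1$ and $b^2|\Rm|<24.5$ on $\mathcal B$. Fix $r_1$ such that B\"ohm's orbit lies in $\mathcal B$ for $r\geq r_1$.

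\begin{claim}\label{claim-disc}
For $(\lambda,s)$ near $(0,0)$, the values at $r_1$ of the regular solutions $(\lambda,1,s)$ form a $C^1$ graph $w=\mathsf W(u)$ over a neighbourhood of $u=0$. The $w_1$-component $w_1^0$ of $\mathsf W(0)$ is nonzero.
\end{claim}

\begin{proof}[Proof of claim \ref{claim-disc}]
Suppose that a variation $(\delta\lambda,\delta s)$ has $\delta u=0$. Then it tends to zero along B\"ohm's orbit. But $\delta\Lambda=\sigma^2\delta\lambda$, so $\delta\lambda=0$. Next, $\delta(Q-mP)=\sigma\,\delta f'$, and $\Delta\,\delta f=\delta s$ because $\Delta f+|\nabla f|^2$ is constant when $\lambda=0$. As $\sigma\sim r$, we have $\delta f'\sim\delta s\cdot r/n$, so $\delta s=0$. This proves the first statement.

The stable manifold of $z_0$ in $I$ is a curve whose orbits converge at rate $e^{-2\nu\tau}$. So it is the $w_2$-axis. B\"ohm's orbit has $u=0$ and does not lie in $I$. Hence $w_1^0\neq0$.
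\end{proof}

Let $z_*=(u_*,0)\in\mathcal B$ be a point of the cone orbit. It corresponds to data in $\mathcal U$. By Lemma \ref{lem-cone}, the limits
$$P_\infty=(A/A_*)^{p/m}(B/B_*)^{3/m},\qquad\zeta_\infty=\log(A/A_*)-\log(B/B_*)$$
are $C^1$ functions near $z_*$. They are constant along orbits, and $\zeta_\infty=0$ on $I$. Put $u(t)=u_*+tu_*^\perp$, where $u_*^\perp$ is a unit vector orthogonal to $u_*$.

\begin{claim}\label{claim-der}
One has $\frac d{dt}P_\infty(u(t),0)|_{t=0}\neq0$ and $\partial_{w_1}\zeta_\infty(z_*)\neq0$.
\end{claim}

\begin{proof}[Proof of claim \ref{claim-der}]
Take $\lambda=1$, and use $\sigma$ as the independent variable on $I$. A variation of the cone orbit satisfies
$$\sigma\partial_\sigma\delta P=(2-Q)\delta P-\delta Q,\qquad\sigma\partial_\sigma\delta Q=\delta Q-Q\,\delta P,\qquad Q=m+\sigma^2/2.$$
So $\delta Q-\delta P=c\sigma^2$ for a constant $c$, and $\sigma\partial_\sigma\delta P=(1-Q)\delta P-c\sigma^2$. If $c=0$, then $\delta P$ is a multiple of $\sigma^{1-m}e^{-\sigma^2/4}$. The variation given by $u(t)$ is nonzero and tends to zero as $\sigma\to0$. So $c\neq0$, and $\delta P_\infty=\lim\delta P=-2c\neq0$.

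A variation of $\zeta$ along the cone orbit satisfies
$$\delta\zeta''+\Big(\frac mr+\frac r2\Big)\delta\zeta'+\frac{2(m-1)}{r^2}\delta\zeta=0.$$
The solution with $\delta\zeta(r_2)=1$ and $\delta\zeta'(r_2)=0$ has limit $1+O(r_2^{-2})$, which is nonzero for large $r_2$. So $d\zeta_\infty(z_*)\neq0$. This differential vanishes on the tangent space of $I$, to which the $w_1$-plane is transverse.
\end{proof}

For $t$ small and $\tau$ large, consider the point
$$z(t,\tau):=\big(u(t),\ e^{\tau\mathsf D}\mathsf W(e^{-2\tau}u(t))\big).$$
It lies on a regular solution $(\lambda,1,s)$, whose parameters are $C^1$ functions of $(t,\tau)$ and tend to $(0,0)$ as $\tau\to\infty$. As $z(t,\tau)$ is close to $z_*$, we have $\lambda>0$ and $s>0$. Its $w$-component equals $(e^{(-\nu+i\omega)\tau}w_1^0,0)+o(e^{-\nu\tau})$, and this expansion may be differentiated once in $t$ and in $\tau$.

By claim \ref{claim-der}, $\partial_t(P_\infty\circ z)$ is bounded away from zero. So the equation $P_\infty(z(t,\tau))=1$ has a $C^1$ solution $t(\tau)\to0$, with $t'(\tau)=O(e^{-\nu\tau})$. Now $\zeta_\infty(u,0)=0$, so $\partial_u\zeta_\infty\to0$ along this curve. Claims \ref{claim-disc} and \ref{claim-der} then give
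$$\zeta_\infty\big(z(t(\tau),\tau)\big)=c_0e^{-\nu\tau}\cos(\omega\tau+\vartheta)+o(e^{-\nu\tau}),\qquad c_0\neq0,$$
and this expansion too may be differentiated once. So the left-hand side has simple zeros $\tau_j\to\infty$.

At these zeros $(A,B)=(A_*,B_*)$, and the map $(t,\tau)\mapsto(P_\infty,\zeta_\infty)$ has invertible differential. This map factors through $\Pi$, so $d\Pi$ is invertible.

Finally we check (\ref{bounds}) for large $j$. Up to $r_1$ the solution converges smoothly to B\"ohm's metric. It then stays in $\mathcal B$ until it reaches $z(t(\tau_j),\tau_j)\to z_*$. From there on, Lemma \ref{lem-cone} shows that $b'$ and $b^2|\Rm|$ converge uniformly to their values on the cone orbit, which are their values at $z_0$. Claim \ref{claim-bohm} and the choice of $\mathcal B$ now give (\ref{bounds}).
\end{proof}

\section{Proof of theorems \ref{main-flat}, \ref{main-flow} and \ref{main-torus}}\label{sec-proofs}

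\begin{lemma}\label{lem-isom}
Let $(M_k,g_k,f_k)$ be given by Theorem \ref{main-surgery}. Its isometry group is compact and embeds in the isometry group of the link. Under this embedding, each Killing field of $M_k$ extends its image. The identity component $K$ has an orbit inside each $D_i$.
\end{lemma}

\begin{proof}
Isometries preserve the nonempty compact set $\{|\Rm|\geq c_k\}$. So the group is compact, and $K$ preserves the part of this set that lies in $D_i$.

If $\varphi$ is an isometry, then $f_k\circ\varphi-f_k$ has a parallel gradient. If this gradient were nonzero, it would be a Killing field with unbounded orbits. So the difference is constant, and it vanishes by the normalization of $f_k$. Thus $\varphi$ commutes with the flow of $\nabla f_k$. In the coordinates of Definition \ref{def-ac} it has the form $(r,x)\mapsto(r,\varphi_X(x))$. Letting $r\to\infty$ shows that $\varphi_X$ is an isometry of the link, and $\varphi_X$ determines $\varphi$.
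\end{proof}

\subsection{Proof of theorem \ref{main-flat}}

Let $M=\R^{p+1}\times\Sp^3$ be an expander given by Proposition \ref{prop-flat}. Let $S=\{e^{\mathbf it}\}$ act by right multiplication. Let $G$ be generated by $O(p+1)$, by $S$, by right multiplication by $\mathbf j$, and by left multiplication by the binary icosahedral group $I^*$.

The group $I^*$ acts on $\Sp^3/S=\Sp^2$ as the rotation group of an icosahedron, and $\mathbf j$ acts as the antipodal map. Let $\mathcal O\subset\{0\}\times\Sp^3$ be the union of the twelve circles over the vertices. Each circle is fixed pointwise by $-1\in O(p+1)$. It is also fixed pointwise by an element of $I^*\cdot S$ that rotates its normal plane in $\Sp^3$ by $2\pi/5$. So condition (i) of Theorem \ref{main-surgery} holds.

To verify (ii), let $h$ be a $G$-invariant solution of $Lh=0$ with $|h|=O(e^{-f/2})$. Let $\bar h$ be its average under left multiplication by $SU(2)$. If $\sigma_1$ is the $1$-form dual to the Hopf field, invariance forces
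$$\bar h=h_0\,dr^2+h_1a^2g_{\Sp^p}+h_2b^2g_{\Sp^3}+u\,b^2\big(\sigma_1^2-\tfrac13g_{\Sp^3}\big).$$
The tensor $\sigma_1^2-\frac13g_{\Sp^3}$ is trace free and divergence free. By symmetry it is an eigentensor of $-(\Delta_{\Sp^3}+2\Rm*)$, which equals $-\Delta_{\Sp^3}+2$ on trace free tensors. Lemma \ref{lem-radial} gives $\bar h=0$.

Let $(E_i)$ be a left invariant orthonormal frame of the unit sphere $\Sp^3$. Complete $(E_i/b)$ to an orthonormal frame by vectors from $\R^{p+1}$. The components of $h$ in this frame are $I^*$-invariant functions on $\Sp^3$ with mean zero. The first nonconstant $I^*$-invariant spherical harmonics have degree $12$, and hence eigenvalue $168$.

In this frame $\nabla_{E_i}=E_i+\omega_i$, where the skew endomorphism $\omega_i$ rotates two orthogonal planes at rates $1$ and $b'$. By (\ref{bounds}), $\omega_i$ acts on $2$-tensors with norm at most $11/5$. Put $\Psi=\int_{\Sp^3}|h|^2$, and view it as an $SU(2)$-invariant function on $M$. Then
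$$\int_{\Sp^3}|\nabla h|^2\geq\frac1{b^2}\Big(\sqrt{168}-\tfrac{11}5\sqrt3\Big)^2\Psi\geq\frac{81}{b^2}\Psi.$$
Using (\ref{bounds}) again,
\begin{equation}\label{psi}
\tfrac12\Delta_f\Psi=\int_{\Sp^3}\big(|\nabla h|^2-2\langle\Rm*h,h\rangle\big)\geq\frac{81-50}{b^2}\Psi.
\end{equation}
As $\Psi\to0$ at infinity, $h=0$. This proves (ii).

Theorem \ref{main-surgery} now gives an expander $M_k$ with link $X_k(A,B)$. The group $\pi_1(M/\Z_k)=\Z_k$ is generated by a Hopf circle, which the surgery kills. So $M_k$ is simply connected.

By Lemma \ref{lem-isom}, the Killing algebra of $M_k$ is $\mathfrak{so}(p+1)\oplus\mathfrak h\oplus\R$ for some $I^*$-invariant subspace $\mathfrak h\subset\mathfrak{su}(2)$. This representation of $I^*$ is irreducible, so $\mathfrak h$ is $0$ or $\mathfrak{su}(2)$.

Suppose that $\mathfrak h=\mathfrak{su}(2)$. Then $K$ acts with cohomogeneity one. Since $M_k$ has one end, $M_k/K$ is a half-line \cite{Mos}. Take an orbit in $D_1$ and an orbit in $D_2$. One of them, say the first, separates the other from infinity. This is impossible, because $M_k\setminus D_1$ is connected and contains both $D_2$ and the end. So $\mathfrak h=0$. \qed

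\begin{proof}[Proof of corollary \ref{coro-ric}]
Suppose that a circle in $SU(2)$ preserves $\mathfrak{Ric}(g_k)$, and let $\varphi$ generate a dense subgroup of it. By \cite[Theorem 1.7]{Der1}, two expanders with the same Ricci flat cone and the same tensor $\mathfrak{Ric}$ are isometric near infinity. Its proof shows that they agree in the coordinates of Definition \ref{def-ac}. So $\varphi$, and then the whole circle, acts isometrically outside a compact set.

The metric is real analytic \cite{Ban} and $M_k$ is simply connected. By \cite{Nom}, the corresponding Killing field extends to all of $M_k$. This contradicts Theorem \ref{main-flat}.
\end{proof}

\subsection{Proof of theorem \ref{main-flow}}

Among the shrinkers of \cite{AK} on $\R^{p+1}\times\Sp^3$, choose one whose cone has radii $(A,B)\in\mathcal V$. Choose $k$ large enough for Theorem \ref{main-flat}. The group $\Z_k$ acts freely on the shrinker and commutes with the left action of $SU(2)$. The quotient is therefore a complete shrinker with an isometric $SU(2)$-action.

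As $t\nearrow0$, its flow converges to the cone over $X_k(A,B)$, smoothly away from the vertex. As $t\searrow0$, the flow of the expander $M_k$ converges in the same sense to the same cone. Time derivatives are determined by spatial ones, so the two flows join smoothly away from the vertex.

By Lemma \ref{lem-isom}, the elements of $SU(2)$ that extend to $t>0$ form a closed subgroup $\Gamma$. Its Lie algebra is zero by Theorem \ref{main-flat}, so $\Gamma$ is finite. Attaching the expander to the cone through the elements of $SU(2)$ gives distinct continuations, parametrized by the cosets of $\Gamma$. \qed

\subsection{Proof of theorem \ref{main-torus}}

Take $F=T\times\Sp^1$ in Section \ref{sec-warped}. As $\kappa=0$, we have $\Pi(b_0,s)=(A(s),b_0B(s))$. So $d\Pi$ is invertible exactly when $A'(s)\neq0$.

If $p\geq2$, then $A$ takes every positive value, by the theorem of Nienhaus and Wink \cite{NW} that every cone over the product of a round sphere and a Ricci flat manifold is the cone of such a warped expander. By Sard's theorem we can choose $s$ with $A'(s)\neq0$ and $A^2<p(p-1)/(m(m-1))$. The last inequality says that the cone has positive scalar curvature.

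If $p=1$, consider the solution of (\ref{lin-ode}) obtained by varying $s$. For small $r$ we have $\delta H\sim r/3$, $\mathsf a'\sim-r/6$ and $\mathsf b'<0$. The system (\ref{lin-ode}) preserves the positivity of $(\delta H,-\mathsf a',-\mathsf b')$. Since $\mathsf a(0)=0$, we get $A'(s)<0$, so any $s>0$ will do.

Fix such an expander $M=\R^{p+1}\times T\times\Sp^1$, and let $S$ rotate the last factor. For an integer $j$, let $T[j]$ be the $j$-torsion subgroup of $T$. Let $G$ be generated by $O(p+1)$, by $O(2)$ acting on $\Sp^1$, by the inversion $y\mapsto-y$ of $T$, and by translations by $T[j]$. Let $o=\{0\}\times\{0\}\times\Sp^1$. Condition (i) holds, since $G$ contains an element acting as $-1$ on the normal space of $o$.

For (ii) we argue as in the proof of Theorem \ref{main-flat}. The average of $h$ over $T$ has the form required in Lemma \ref{lem-radial}, with constant trace free tensors $\mathsf k_i$. So it vanishes. The components of $h$ are then $T[j]$-invariant functions on $T$ with mean zero, and the first eigenvalue on such functions is $j^2\lambda_1(T)$. By Lemma \ref{lem-cone}, $b'$ and $b^2|\Rm|$ are bounded. For large $j$, the computation (\ref{psi}) shows that $\int_T|h|^2$ is a subsolution of $\Delta_f$, and so $h=0$.

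Theorem \ref{main-surgery} gives expanders $M_{j,k}$ for all large $j$ and all $k\geq k_0(j)$. Their link is a product $\Sp^p\times T\times\Sp^1$ that does not depend on $j$. The surgery kills the class of the last circle. So $\pi_1(M_{j,k})=\pi_1(T)$, and $\pi_1(M_{j,k},X)$ is trivial.

By Lemma \ref{lem-isom}, $K=SO(p+1)\times T'\times\Sp^1$ for a subtorus $T'\subset T$. The orbits of a circle in $T'$ are freely homotopic to one another. Near infinity they are not contractible in $M_{j,k}$, while one of them lies in the simply connected set $D_1$. So $T'$ is trivial.

Finally, the diffeomorphism type of $M_{j,k}$ does not depend on $k$. The discs $D^2\times\{*\}\subset D_i$ have homologous boundaries in the complement of the surgery regions. The exact sequence of the pair then gives $b_2(M_{j,k})\geq j^{q-1}-1$. Choose $N$ values of $j$ with distinct second Betti numbers, and one $k$ that is large enough for all of them. \qed

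\appendix

\section{Soliton equations}\label{app}

We write $(\Rm*h)_{ij}=R_{ikjl}h_{kl}$, with the sign for which $\Rm*g=\Ric$. The symbol $|\Rm|$ denotes the operator norm of $h\mapsto\Rm*h$, and $\Delta_f=\Delta+\nabla_{\nabla f}$. On a normalized gradient expander,
\begin{equation}\label{app-id}
\Delta f=R+\frac n2,\qquad\Delta_f\Big(f+\frac n2\Big)=f+\frac n2.
\end{equation}

Given a metric $\hat g$ and a vector field $\hat V$, let $W(g)^l=g^{ij}(\Gamma(g)-\Gamma(\hat g))_{ij}^l$ be the DeTurck field. Its linearization at $\hat g$ is $W'(h)=\Div h-\frac12\nabla\tr h$. For $g=\hat g+h$, and with $\mathcal R$ and $\hat L$ defined as in Section \ref{sec-surgery}, one has
\begin{equation}\label{app-deturck}
-2\Ric(g)-g+\Li_{\hat V+W(g)}g=\mathcal R+\mathcal R^T+\hat Lh+\mathcal R*h+\mathcal Q(h).
\end{equation}
Here $\mathcal R*h$ is a sum of contractions of $\mathcal R\otimes h$. The term $\mathcal Q(h)$ does not involve $\hat V$. It is a sum of contractions of $h\otimes\hat\nabla^2h$, $\hat\nabla h\otimes\hat\nabla h$ and $\Rm(\hat g)\otimes h\otimes h$, with coefficients depending smoothly on $h$. On a gradient expander $\mathcal R=0$. So $Lh=0$ says that $(h,W'(h))$ solves the linearization of $2\Ric+g=\Li_Vg$.

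Finally, consider a warped product $g_B+b^2g_F$ with $q=\dim F$, and a function $f$ on the base. Let $\mathsf k$ be a family of trace free and divergence free tensors on $F$, parametrized by the base. Then
\begin{equation}\label{app-tt}
L(b^2\mathsf k)=b^2\Big(\Delta^{B}_{f+q\log b}\,\mathsf k+b^{-2}(\Delta_F+2\Rm_F*)\mathsf k\Big).
\end{equation}

\end{document}
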